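\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[all]{xy}

\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cl}{\mathscr{L}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\vx}{\vec{x}}
\newcommand{\vc}{\vec{c}}
\newcommand{\vw}{\vec{\omega}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
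\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Log}{Log}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Positivity in genus zero]{Positivity of the Hausel--Letellier--Rodriguez-Villegas polynomials in genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16G20, 14H60, 05E05}
\keywords{Kac polynomial; weighted projective line; canonical algebra; Macdonald polynomial; Hecke modification.}

\begin{abstract}
We study the polynomials that count absolutely indecomposable vector bundles without
global sections on a weighted projective line. We show that their coefficients are
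nonnegative and do not decrease when the degree of the bundles drops by one.
Together with a formula of Mellit, this proves the positivity conjecture of Hausel,
Letellier and Rodriguez-Villegas in genus zero, for any number of punctures and
arbitrary partitions. Through a derived equivalence, it also shows that all Kac
polynomials of canonical algebras have nonnegative coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Kac \cite{Kac} proved that the absolutely indecomposable representations of a quiver
over $\F_q$ with a fixed dimension vector are counted by a polynomial in $q$, and he
conjectured that its coefficients are nonnegative. Crawley-Boevey and Van den Bergh
\cite{CV} confirmed this for indivisible dimension vectors. The general case is due
to Hausel, Letellier and Rodriguez-Villegas \cite{HLV2}, and a second proof was given
by Davison \cite{Dav}. Schiffmann \cite{Sch} found analogous polynomials for vector
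bundles on curves, and Plamondon and Schiffmann \cite{PS} found them for modules over
canonical algebras.

In 2011, Hausel, Letellier and Rodriguez-Villegas \cite{HLV1} used Macdonald
polynomials to attach a rational function $\HH_\bmu(z,w)$ to a genus and a tuple
$\bmu$ of partitions of one integer. They conjectured that $\HH_\bmu(-z,w)$ is a
polynomial with nonnegative integer coefficients, and that it gives the mixed Hodge
polynomial of a character variety \cite[Conj.~1.2.1]{HLV1}. In genus zero it is a
function of $q=z^2$ and $t=w^2$, and we write it as $\HH_\bmu(q,t)$. Mellit proved
polynomiality \cite{Me1}. Positivity is known at $t=0$, where one gets the Kac
polynomial of a star-shaped quiver \cite{HLV1,HLV2}, and at $t=1$, where one gets a
Poincar\'e polynomial \cite{Me2}. To our knowledge, positivity in both variables has
remained open, and so has positivity of the Kac polynomials of canonical algebras.

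Recently, Chen, Deng and Ruan \cite{CDR} computed Hall polynomials for tame quivers
by moving to a weighted projective line. There they use the $3\times3$ diagrams of
Green's formula \cite{Gr} to reduce a bundle to smaller ones, and a derived
equivalence brings the answer back to modules. We work in the same setting and also
pass to modules by a derived equivalence; a similar diagram appears in
Lemma \ref{lem:Green}.

In this paper we prove that in genus zero
\[ \HH_\bmu(q,t)\in\N[q,t]\quad\text{for all }\bmu, \]
and that the Kac polynomials of canonical algebras lie in $\N[q]$; see
Theorems \ref{thm:HLV} and \ref{thm:canonical}. By \cite{Me2}, the coefficient
of $t^d$ in $\HH_\bmu/(1-t)$ is a polynomial $A_{\bmu,d}(q)$ that counts certain
absolutely indecomposable bundles on a weighted projective line. We construct finite
dimensional graded vector spaces $V_d$ with Hilbert polynomials $A_{\bmu,d}$,
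together with injections
\[ V_0\lra V_1\lra V_2\lra\cdots. \]
The space $V_d$ is a twisted cohomology of the stack of bundles with an automorphism.
We deduce its purity from the acyclicity lemma of commutative algebra. We then show
that a class in $V_d$ is determined by its restriction to the identity automorphism.
After this restriction, Hecke modification at a point is given by a triangular
operator, which yields the injections. We do not treat higher genus, and we do not
prove the identification with the mixed Hodge polynomial.

Several ingredients come from earlier work. The stratification by Jordan type is due
to Schiffmann and Mozgovoy \cite{Sch,MS}, and Davison \cite{Dav} used such a
stratification to prove purity for quivers. The twist by a primitive root of unity
comes from \cite{HV}. The argument with the diagonal is that of Ellingsrud and
Str\o mme \cite{ES}, in the form used for rigid objects in \cite{CEFR}. Depth arguments
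for equivariant cohomology appear in \cite{Duf,AFP}. Proposition \ref{prop:identity}
is an analogue of the theorems on tautological generation in \cite{Mar,MN}, and Hecke
operators are used to compare Higgs bundles of different degrees in \cite{HMMS}.

Section 2 fixes notation and states Mellit's formula. In Section 3 we study bundles
with a nilpotent endomorphism. Section 4 constructs the spaces $V_d$ and the maps
between them. The two positivity theorems are deduced in Section 5.

\section{Preliminaries}

\subsection{Negative bundles on a weighted projective line}

Let $\X$ be a weighted projective line over $\F_q$ with weights $p_1,\dots,p_k$ at $k$
rational points. We use the notation of \cite{GL}, so $\vc$ is the canonical element
and $\vw$ is the dualizing element. The category $\coh\X$ is hereditary and has Serre
duality $D\Ext^1(E,F)\cong\Hom(F,E(\vw))$. We write $\langle-,-\rangle$ for its Euler
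form. The bundle
\[ T=\bigoplus_{0\le\vx\le\vc}\co(\vx) \]
is a tilting object, and $\End(T)$ is a canonical algebra. We fix a total order on the
group $K_0(\X)$ in which every nonzero sheaf has positive class. One such order
compares ranks first, then degrees, and then the remaining coordinates.

A vector bundle $E$ on $\X$ amounts to a bundle $\bar E$ on $\mathbb P^1$ with a flag
of length $p_i$ in its fibre at the $i$-th weighted point \cite{Len}. The dimensions
of the successive quotients of these flags form a tuple $\bmu=(\mu^1,\dots,\mu^k)$ of
compositions of $r=\rk E$, called the \emph{type} of $E$. The class of $E$ in
$K_0(\X)$ is equivalent to the pair $(\bmu,\deg\bar E)$.

Call a vector bundle $E$ \emph{negative} if $\Hom(\co,E)=H^0(\bar E)$ vanishes. This
is equivalent to $\Hom(T,E)=0$. Negative bundles are closed under subsheaves and
extensions, and they satisfy $\deg\bar E=-r-d$ with $d\ge0$. Those of a given class
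$\alpha$ form a smooth quotient stack $\fB_\alpha$ of finite type. Put $I=T(\vw)$.

\begin{lemma}\label{lem:embed}
Every subsheaf of $I^N$ is negative. If $E$ is negative, then $\Ext^1(E,I)=0$ and $E$
embeds into $I^n$, where $n=\langle E,I\rangle$.
\end{lemma}

\begin{proof}
Serre duality gives $\Hom(T,I)=0$ and $\Ext^1(E,I)\cong D\Hom(T,E)=0$. Let $K$ be the
kernel of the universal map $E\to I^n$. Since $E/K$ is negative, the restriction map
$\Hom(E,I)\to\Hom(K,I)$ is onto. This map is zero by the definition of $K$, so
$\Hom(K,I)=0$. Also $\Ext^1(K,I)=0$, since $K$ is negative. As $I$ is a tilting
object, $K=0$.
\end{proof}

\subsection{Mellit's formula}

Let $\widetilde H_\lambda[X;q,t]$ be the modified Macdonald polynomials, and let
$a(s)$ and $l(s)$ be the arm and leg lengths of a box $s\in\lambda$. Put
\[ \Omega=\sum_\lambda\frac{\prod_{i=1}^k\widetilde H_\lambda[X_i;q,t]}
{\prod_{s\in\lambda}(q^{a(s)}-t^{l(s)+1})(q^{a(s)+1}-t^{l(s)})}. \]
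Following \cite{HLV1}, define $\HH_\bmu(q,t)$ as the coefficient of the monomial
$X_1^{\mu^1}\cdots X_k^{\mu^k}$ in $(q-1)(1-t)\Log\Omega$. Here $\Log$ is the
plethystic logarithm.

Let $A_{\bmu,d}(q)$ be the number of isomorphism classes of absolutely indecomposable
negative bundles of type $\bmu$ with $\deg\bar E=-r-d$. Twisting by
$\co_{\mathbb P^1}(1)$ identifies them with the absolutely indecomposable parabolic
bundles of degree $-d$ whose underlying bundle has no subbundle of positive degree.

\begin{theorem}[Mellit \cite{Me1,Me2}]\label{thm:Mellit}
We have $\HH_\bmu\in\Z[q,t]$, and
\[ \sum_{d\ge0}A_{\bmu,d}(q)\,t^d=\frac{\HH_\bmu(q,t)}{1-t}. \]
\end{theorem}

More precisely, \cite{Me2} shows that $\Omega$ counts such parabolic bundles together
with a nilpotent endomorphism. The passage to indecomposable bundles is the
Krull--Schmidt identity used in \cite{Sch,MS,Me2}. In particular, $A_{\bmu,d}$ is a
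polynomial that depends neither on the field nor on the weighted points.

\subsection{Cohomology of stacks}

All stacks below are quotient stacks of finite type over $\F_q$. We write $H^*$ and
$H^*_c$ for their geometric cohomology with coefficients in $\Ql$, and we usually omit
Tate twists. We use the six operations and Poincar\'e duality \cite{LO}, and the trace
formula \cite{Beh}. We also use that the Frobenius weights on $H^n_c$ are at most $n$
\cite{Sun}. A graded Frobenius module is called \emph{Tate} if it vanishes in odd
degrees and all eigenvalues in degree $2n$ equal $q^n$. The graded dual of
$H^*_c(\fX)$ is denoted by $M(\fX)$. It is a module over $H^*(\fX)$.

We need the following form of the acyclicity lemma of Peskine and Szpiro \cite{PSz}.

\begin{lemma}\label{lem:acyclic}
Let $\fm$ be an ideal of a noetherian ring $R$, and let $0\to L_n\to\cdots\to L_0$ be
a complex of $R$-modules whose homology is killed by a power of $\fm$. Assume that,
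for each $i$, the ideal $\fm$ contains a sequence of length $i$ that is regular on
$L_i$. Then the complex is exact at $L_i$ for all $i\ge1$.
\end{lemma}

\begin{proof}
The local cohomology $H^j_\fm(L_i)$ vanishes for $j<i$. Let $i\ge1$, and assume
exactness at all terms to the left of $L_i$. Write $B\subseteq Z\subseteq L_i$ for the
boundaries and the cycles. Then $L_n,\dots,L_{i+1}$ resolve $B$, so $H^j_\fm(B)=0$ for
$j\le i$. Moreover $H^0_\fm(Z)=0$. Hence $Z/B=H^0_\fm(Z/B)$ embeds into
$H^1_\fm(B)=0$.
\end{proof}

\section{Bundles with a nilpotent endomorphism}

In this section and the next we fix $r\ge1$ and consider bundles of rank at most $r$.
We assume that the characteristic is larger than $r$ and all $p_i$, that
$q\equiv1\pmod r$, and that $\X$ has an ordinary rational point $x$. By
Theorem \ref{thm:Mellit} this costs no generality. We regard $\X$ as a smooth proper
stacky curve. A map in a family of sheaves is called injective if it is injective on
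every geometric fibre.

\subsection{Chains of bundles}

Let $\bb=(\beta_1,\dots,\beta_s)$ be a sequence of classes of positive rank. Let
$\fB_\bb$ be the stack of chains of injections $B_s\to\cdots\to B_1$, where $B_j$ is a
negative bundle of class $\beta_j$.

\begin{proposition}\label{prop:chains}
The stack $\fB_\bb$ is smooth. Its cohomology ring is generated by the Chern classes
of the complexes $\RHom(L,B_j)$, where $1\le j\le s$ and $L$ runs over the line
bundles $\co(\vx)$ with $0\le\vx\le\vc$.
\end{proposition}

\begin{proof}
For two chains $B$ and $C$ of sheaves there is a triangle
\begin{equation}\label{eq:chains}
\RHom(B,C)\lra\bigoplus_j\RHom(B_j,C_j)\lra\bigoplus_{j<s}\RHom(B_{j+1},C_j).
\end{equation}
If $B$ consists of injections, then each map $\Ext^1(B_j,C_j)\to\Ext^1(B_{j+1},C_j)$
is onto, since $\coh\X$ is hereditary. Hence $\Ext^i(B,C)=0$ for $i\ge2$. Taking $C=B$
shows that $\fB_\bb$ is smooth.

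By Lemma \ref{lem:embed}, the spaces $\Hom(B_1,I^N)$ form a vector bundle over
$\fB_\bb$. The injective maps form an open substack $P$. It is the scheme of flags of
subsheaves of $I^N$ with classes $\bb$, so it is smooth and projective \cite{OS}. With
$n=\langle\beta_1,I\rangle$, the complement of $P$ has codimension at least
$\lfloor N/n\rfloor$, again by Lemma \ref{lem:embed}. Thus $H^i(\fB_\bb)=H^i(P)$ for
fixed $i$ and large $N$. It suffices to show that $H^*(P)$ equals its subring $S$
generated by the stated Chern classes.

View $I^N$ as a constant chain, and let $(B,B')$ be a point of $P\times P$. By
\eqref{eq:chains} we have $\Ext^1(B,I^N)=\Ext^1(B_1,I^N)=0$. Since also
$\Ext^2(B,B')=0$, we obtain $\Ext^i(B,I^N/B')=0$ for $i\ge1$. So the spaces
$\Hom(B,I^N/B')$ form a vector bundle $\mathcal G$ on $P\times P$. Along the diagonal
it is the tangent bundle of $P$, and the section $B\to I^N\to I^N/B'$ has the diagonal
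as its zero scheme. Hence the class of the diagonal is the top Chern class of
$\mathcal G$.

The line bundles $L$ form a full exceptional collection. Therefore, in the $K$-theory
of $\X\times P$, the family $B_j$ is a sum of terms $L\boxtimes G$, where $G$ is an
integer combination of the $\RHom(L',B_j)$. By \eqref{eq:chains}, the Chern classes of
$\mathcal G$ lie in $S\otimes S$. The diagonal acts on $H^*(P)$ as the identity, so
$S=H^*(P)$.
\end{proof}

\subsection{Green's diagram and the Jordan strata}

Let $\fN_\alpha$ be the stack of pairs $(E,\varphi)$, where $E$ is a negative bundle
of class $\alpha$ and $\varphi$ is a nilpotent endomorphism of $E$. Put
$K_j=\Ker\varphi^j$ and $B_j=K_j/K_{j-1}$. The $B_j$ are vector bundles, and
$\varphi$ induces injections $B_{j+1}\to B_j$. Fixing the classes $\beta_j$ of the
nonzero $B_j$ defines finitely many locally closed substacks
$\fN_\bb\subseteq\fN_\alpha$. They are the flattening strata for the cokernels of the
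powers of $\varphi$. The next lemma is the analogue for weighted projective lines of a
result in \cite{Sch,MS}.

\begin{lemma}\label{lem:Green}
The map $\fN_\bb\to\fB_\bb$ is a composite of torsors under vector bundle stacks.
Consequently, $\fN_\bb$ is smooth, $H^*(\fN_\bb)=H^*(\fB_\bb)$, and
$H^*_c(\fN_\alpha)$ is Tate.
\end{lemma}

\begin{proof}
We use induction on $s$. For $s=1$ the map is an isomorphism. For $s>1$, let
$\varphi'$ be the endomorphism induced on $E'=E/K_1$, and put $E''=\im\varphi'$. Then
$(E',\varphi')$ belongs to $\fN_{\bb'}$ with $\bb'=(\beta_2,\dots,\beta_s)$, and
$\Ker\varphi'=B_2$. Writing $\varphi=\iota\pi$, we obtain a commutative diagram whose
rows and columns are short exact sequences:
\[
\xymatrix@R=1.4em{
B_2\ar[r]\ar[d] & E'\ar[r]^{\varphi'}\ar[d]^{\iota} & E''\ar[d]\\
B_1\ar[r]\ar[d] & E\ar[r]^{\pi}\ar[d] & E'\ar[d]\\
B_1/B_2\ar[r] & E/\iota E'\ar[r] & E'/E''.}
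\]
Conversely, suppose that $(E',\varphi')$ and the injection $B_2\to B_1$ are given. To
complete the diagram is to choose an extension of $E'$ by $B_1$, together with an
isomorphism between its restriction to $E''$ and the pushout of the first row. As in
the proof of Green's formula, this is possible because
$\Ext^1(E',B_1)\to\Ext^1(E'',B_1)$ is onto. The choices form a torsor under the vector
bundle stack attached to $\RHom(E'/E'',B_1)[1]$. For each choice, $\iota$ is
injective, $E$ is negative, and $\varphi=\iota\pi$ is nilpotent with kernel $B_1$.
This gives the induction step.

Such torsors are smooth and do not change cohomology. By
Proposition \ref{prop:chains} and Poincar\'e duality, $H^*_c(\fN_\bb)$ is Tate. The
long exact sequences of the stratification give the same for $\fN_\alpha$.
\end{proof}

\subsection{A regular sequence}

Let $\fX$ be a stack that carries a family $E$ of vector bundles on $\X$. We denote by
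$\fX^\circ\to\fX$ the $\Gm$-torsor of trivializations of $\det E_x$. Let
$\pi_n\in H^{2n}(\fX)$ be the $n$-th power sum of the Chern roots of $E_x$. On a
product of such stacks we use the direct sum of the families.

\begin{lemma}\label{lem:depth}
Let $\fX=\fN_{\alpha_1}\times\cdots\times\fN_{\alpha_m}$, where each
$r_j=\rk\alpha_j$ is positive. Then $H^*_c(\fX^\circ)$ is Tate, and
$\pi_2,\dots,\pi_m$ is a regular sequence on $M(\fX^\circ)$. Moreover, the pullback
$H^*(\fN_\bb)\to H^*(\fN_\bb^\circ)$ is onto for every $\bb$.
\end{lemma}

\begin{proof}
Tensoring with a line defines a map $\fN_{\alpha_j}^\circ\times B\Gm\to\fN_{\alpha_j}$.
It is the gerbe of $r_j$-th roots of $\det E_x$, so it induces isomorphisms on $H^*$
and $H^*_c$. The same holds for each $\fN_\bb$, which proves the last assertion.

Let $u_j$ be the first Chern class on the $j$-th copy of $B\Gm$. Up to a shift of
degrees, we obtain $M(\fX)=M_0[u_1,\dots,u_m]$ for a graded space $M_0$. On this
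module
\[ \pi_n=\sum_{j=1}^m r_ju_j^n+(\text{terms of lower degree in }u_1,\dots,u_m). \]
The polynomials $\sum_jr_ju_j^n$ with $1\le n\le m$ have no common zero other than the
origin. Indeed, group the equal nonzero values among the $u_j$ and use the
Vandermonde determinant; a nonempty sum of the $r_j$ would have to vanish. So these
polynomials form a regular sequence. Filtering by the degree in the $u_j$ shows that
$\pi_1,\dots,\pi_m$ is regular on $M(\fX)$.

The class $\pi_1$ is the Chern class of the torsor $\fX^\circ\to\fX$. The Gysin
sequence now identifies $H^n_c(\fX^\circ)$ with the kernel of $\pi_1$ on
$H_c^{n-2}(\fX)(-1)$. Thus $H^*_c(\fX^\circ)$ is Tate, and $M(\fX^\circ)$ is a shift
of $M(\fX)/\pi_1M(\fX)$.
\end{proof}

\section{Kac polynomials and the inertia stack}

Let $\alpha$ be a class of rank $r$. Let $\fI_\alpha$ be the stack of pairs
$(E,\bar g)$, where $E\in\fB_\alpha$ and $\bar g\in\Aut(E)/\Gm$. The lifts $g$ of
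$\bar g$ with $\det g=1$ form a torsor under the $r$-th roots of unity. A faithful
character of this group defines a local system $\cl$ of rank one on $\fI_\alpha$. Its
trace of Frobenius at $(E,\bar g)$ is $\chi(\det g)$, where $\chi$ is a character of
$\F_q^\times$ of order $r$. We put
\[ V_\alpha=H^*_c(\fI_\alpha^\circ,\cl). \]
The map $(E,\varphi)\mapsto(E,1+\varphi)$ identifies $\fN_\alpha$, up to nilpotents,
with the closed substack on which $g$ has only one eigenvalue. The sheaf $\cl$ is
trivial there.

\subsection{Purity of $V_\alpha$}

\begin{lemma}\label{lem:count}
The space $V_\alpha$ is finite dimensional. The alternating trace of the $e$-th power
of Frobenius on $V_\alpha$ is the number of absolutely indecomposable negative bundles
of class $\alpha$ over $\F_{q^e}$.
\end{lemma}

\begin{proof}
Let $E$ be a geometric point of $\fB_\alpha$. The restriction of $\cl$ to the
connected group $\Aut(E)/\Gm$ is a character sheaf. If $E$ has a summand of rank $r'$
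with $0<r'<r$, then this sheaf is nontrivial on the copy of $\Gm$ that scales the
summand. In that case its compactly supported cohomology vanishes. So the direct image
with compact supports of $\cl$ on $\fB_\alpha^\circ$ has nonzero stalks only at
indecomposable bundles. At these points the stabilizers contain no nontrivial torus.
A constructible complex on a quotient stack with such stabilizers has finite
dimensional cohomology with compact supports. This proves the first assertion.

For the second we may take $e=1$. The trace formula gives
\[ \sum_{[E]}\frac1{|\Aut E|}\sum_{g\in\Aut E}\chi(\det g), \]
which counts the bundles $E$ for which $\chi\circ\det$ is trivial. If $E$ is
absolutely indecomposable, then every $\det g$ is an $r$-th power. Otherwise some
automorphism has determinant $z^{r'}$, where $z$ generates $\F_q^\times$ and $0<r'<r$.
To find it, scale a proper summand if there is one. If there is none, use the
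surjectivity of the norm on a proper field extension of $\F_q$ inside $\End(E)$.
\end{proof}

For positive integers $r_1,\dots,r_m$ with sum $r$, consider the torus $\Gm^m/\Gm$
with the Kummer sheaf $\cl$ of trace $\chi(\prod_jy_j^{r_j})$. Let $C_m$ be the open
subset where the coordinates $y_j$ are pairwise distinct.

\begin{lemma}\label{lem:conf}
The space $H^n_c(C_m,\cl)$ vanishes for $n\ne m-1$, and it has weight zero for
$n=m-1$.
\end{lemma}

\begin{proof}
For $m=1$ the torus is a point. For $m\ge2$ the sheaf $\cl$ is nontrivial on the
torus, so its cohomology there vanishes. Hence
$H^n_c(C_m,\cl)\cong H_c^{n-1}(Y,\cl)$, where $Y$ is the complement of $C_m$. Now $Y$
is stratified by spaces $C_{m'}$ with $m'<m$, carrying sheaves of the same form. By
induction, $H^n_c(C_m,\cl)$ has weight zero and vanishes for $n\ge m$. It vanishes for
$n<m-1$ because $C_m$ is smooth and affine of dimension $m-1$.
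\end{proof}

\begin{theorem}\label{thm:pure}
The restriction $V_\alpha\to H^*_c(\fN_\alpha^\circ)$ is injective. In particular,
$V_\alpha$ is Tate. If $\alpha$ has type $\bmu$ and degree $-r-d$, then
\[ A_{\bmu,d}(q)=\sum_n(\dim V_\alpha^{2n})\,q^n. \]
\end{theorem}

\begin{proof}
Stratify $\fI_\alpha^\circ$ by the number $m$ of distinct eigenvalues of $g$. Ordering
the eigenvalues and splitting $E$ into generalized eigenspaces gives an $S_m$-torsor
over the $m$-th stratum. Up to nilpotents, this torsor is
\[ \coprod_{\alpha_1+\cdots+\alpha_m=\alpha}
C_m\times(\fN_{\alpha_1}\times\cdots\times\fN_{\alpha_m})^\circ, \]
and $\cl$ becomes the Kummer sheaf of Lemma \ref{lem:conf}. Let $W_m$ be the compactly
supported cohomology of $\cl$ on the $m$-th stratum. It is the $S_m$-invariant part of
the cohomology of this torsor. By Lemmas \ref{lem:depth} and \ref{lem:conf}, the space
$W_m^n$ is pure of weight $n-m+1$, and $\pi_2,\dots,\pi_m$ is regular on the graded
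dual of $W_m$.

The spectral sequence of the stratification starts with the complex
\[ W_1\lra W_2\lra\cdots\lra W_r \]
and converges to $V_\alpha$. Its $i$-th differential goes from a subquotient of
$W_m^n$ to a subquotient of $W_{m+i}^{n+1}$. Comparing weights shows that it vanishes
for $i\ge2$. Hence the cohomology of the displayed complex is finite dimensional, by
Lemma \ref{lem:count}.

The differentials are linear over $R=\Ql[\pi_2,\dots,\pi_r]$. Let $L_i$ be the graded
dual of $W_{i+1}$, and let $\fm=(\pi_2,\dots,\pi_r)$. Lemma \ref{lem:acyclic} applies
to $L_{r-1}\to\cdots\to L_0$. So the displayed complex is exact except at $W_1$, and
$V_\alpha$ is the kernel of $W_1\to W_2$. Since $W_1=H^*_c(\fN^\circ_\alpha)$, the
first two assertions follow. By Lemma \ref{lem:count}, the last formula holds with $q$
replaced by any $q^e$. It is therefore an identity of polynomials.
\end{proof}

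\subsection{Restriction to the identity}

The equation $\bar g=1$ defines a closed embedding of $\fB_\alpha$ into $\fI_\alpha$.
We show that no class in $V_\alpha$ is lost on restricting to it. For this we move
each Jordan stratum with $\varphi\ne0$ into the locus with two eigenvalues.

Fix $\bb=(\beta_1,\dots,\beta_s)$ with sum $\alpha$ and $s\ge2$. Put
$r_1=\rk\beta_1$, so that $0<r_1<r$. Let $\fA$ be the stack of triples $(E,g,y)$,
where $E\in\fB_\alpha$, $y\in\Gm$, and $g$ is an automorphism of $E$ with
characteristic polynomial $(Z-1)^{r_1}(Z-y)^{r-r_1}$. The map $\fA\to\fI_\alpha$ is
finite, and the fibre of $\fA$ over $y=1$ is $\fN_\alpha$, up to nilpotents. The
pullback of $\cl$ to $\fA$ comes from the Kummer sheaf of trace $\chi(y^{r-r_1})$ on
$\Gm$.

For a point of $\fA$ put
\[ K_j=\Ker\big((g-1)(g-y)^{j-1}\big),\qquad j\ge1. \]
Let $\fZ\subseteq\fA$ be the flattening stratum on which $K_j$ has class
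$\beta_1+\cdots+\beta_j$ for $1\le j\le s$. Its fibre over $y=1$ is $\fN_\bb$.

\begin{lemma}\label{lem:family}
The map $y:\fZ\to\Gm$ is smooth, and the restriction
$H^*_c(\fZ^\circ,\cl)\to H^*_c(\fN_\bb^\circ)$ is zero.
\end{lemma}

\begin{proof}
Put $E'=E/K_1$ and $\bb'=(\beta_2,\dots,\beta_s)$, and let $g'$ be the automorphism
induced on $E'$. We claim that the map
\[ \fZ\lra\fN_{\bb'}\times\Gm,\qquad(E,g,y)\longmapsto(E',g'-y,y), \]
is smooth. A point of a fibre is a factorization
$E'\xrightarrow{\iota}E\xrightarrow{\pi}E'$ of $g'-1$, with $\iota$ injective and
$\pi$ surjective; one recovers $g$ as $1+\iota\pi$. The obstructions to deforming such
a factorization lie in the second hypercohomology group of the complex of sheaves
\[ \mathcal{E}nd(E)\lra\mathcal{H}om(E',E)\oplus\mathcal{H}om(E,E')
\lra\mathcal{E}nd(E'), \]
placed in degrees $0,1,2$. Its maps are $h\mapsto(h\iota,-\pi h)$ and
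$(a,b)\mapsto\pi a+b\iota$.

The second map is onto because $\pi$ is onto. At the generic point the complex is also
exact in the middle. Indeed, let $\pi a+b\iota=0$ and choose $h_0$ with $h_0\iota=a$.
Then $b+\pi h_0$ vanishes on $\im\iota$, so it equals $\pi h_1$ for some $h_1$ with
$h_1\iota=0$. The element $h_0-h_1$ maps to $(a,b)$. Thus the middle cohomology sheaf
is a torsion sheaf. As $\X$ is a curve, the obstruction group vanishes. This proves
the claim, and the first assertion follows from Lemma \ref{lem:Green}.

Let $i:\fN_\bb^\circ\to\fZ^\circ$ be the inclusion. By Poincar\'e duality, the second
assertion says that the Gysin map
\[ i_*:H^*(\fN_\bb^\circ)\lra H^{*+2}(\fZ^\circ,\cl^{-1}) \]
is zero. By Proposition \ref{prop:chains} and Lemmas \ref{lem:Green} and
\ref{lem:depth}, the ring $H^*(\fN_\bb^\circ)$ is generated by the Chern classes of
the $\RHom(L,K_j/K_{j-1})$. These classes are defined on all of $\fZ^\circ$, so $i^*$
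is onto. The projection formula gives $i_*i^*a=a\cdot i_*(1)$. Since $y$ is smooth,
$i_*(1)$ is the pullback of a class in the second cohomology group of a local system
on $\Gm$. That group is zero, because $\Gm$ is an affine curve.
\end{proof}

\begin{proposition}\label{prop:identity}
The restriction $\rho:V_\alpha\to H^*_c(\fB_\alpha^\circ)$ is injective.
\end{proposition}

\begin{proof}
Order the sequences $([K_1],[K_2],\dots)$ lexicographically, using the total order on
$K_0(\X)$. Under specialization, the flat limit of a kernel is a subsheaf of the new
kernel. So each $[K_j]$ can only increase. Hence the union $\fN_{\succeq\bb}$ of
$\fN_\bb$ with all larger strata is closed in $\fN_\alpha$, and so is the union
$\fN_{\succ\bb}$ of the larger strata. The largest stratum is $\fB_\alpha$.

We show by descending induction on $\bb$ that $\Ker\rho$ restricts to zero on
$\fN^\circ_{\succeq\bb}$. By Theorem \ref{thm:pure}, this proves the proposition. Let
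$\bb\ne(\alpha)$, and suppose that $\Ker\rho$ restricts to zero on
$\fN^\circ_{\succ\bb}$.

The same order defines closed substacks $\fA_{\succ\bb}\subseteq\fA_{\succeq\bb}$ of
$\fA$, whose difference is $\fZ$. Their fibres over $y=1$ are $\fN_{\succ\bb}$ and
$\fN_{\succeq\bb}$. For $y\ne1$ we may write $g=(1+\varphi_1)\oplus y(1+\varphi_2)$
with $\varphi_1,\varphi_2$ nilpotent, and the kernels $K_j$ depend only on
$\varphi_1$ and $\varphi_2$. Therefore the part $\fA'$ of $\fA^\circ_{\succ\bb}$ over
$y\ne1$ is the product of a stack with $\Gm\setminus\{1\}=C_2$. By
Lemma \ref{lem:conf}, the weights on $H^n_c(\fA',\cl)$ are at most $n-1$.

Consider the pullback of $\Ker\rho\cap V_\alpha^n$ to $\fA^\circ_{\succ\bb}$. It
vanishes on the fibre over $y=1$, so it lies in the image of $H^n_c(\fA',\cl)$. But
$\Ker\rho\cap V_\alpha^n$ is stable under Frobenius and pure of weight $n$. Hence this
pullback is zero.

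It follows that the pullback to $\fA^\circ_{\succeq\bb}$ of any $v\in\Ker\rho$ is the
extension by zero of a class $w\in H^*_c(\fZ^\circ,\cl)$. The restriction of $v$ to
$\fN^\circ_{\succeq\bb}$ is then the extension by zero of the restriction of $w$ to
$\fN^\circ_\bb$. This is zero by Lemma \ref{lem:family}.
\end{proof}

\subsection{Hecke modifications}

Fix a type $\bmu$ of rank $r$. We write $\fB_d$, $\fI_d$ and $V_d$ for the objects
attached to the class of type $\bmu$ and degree $-r-d$.

Let $\fH$ be the stack of inclusions $E'\subset E$ of vector bundles, where
$E'\in\fB_{d+1}$ and $E/E'$ has length one and is supported at $x$. Let
$j:\fH^+\to\fH$ be the open substack on which $E$ is negative. Since subsheaves of
negative bundles are negative, both projections
\[ p:\fH^+\lra\fB_d,\qquad p':\fH\lra\fB_{d+1} \]
are $\mathbb P^{r-1}$-bundles. A local parameter at $x$ identifies $\det E_x$ with
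$\det E'_x$, so we use the same letters for the maps between the torsors.

Put $Q=E/E'$, and let $N$ be the kernel of $E_x\to Q$. Then $E'_x$ is an extension of
$N$ by $Q$. The relative tangent bundles of $p$ and $p'$ are $T_p=\Hom(N,Q)$ and
$T_{p'}=\Hom(Q,N)$. In particular, their Euler classes satisfy
$e(T_{p'})=(-1)^{r-1}e(T_p)$. Define a map of degree zero by
\[ h_0:H^*_c(\fB_d^\circ)\lra H^*_c(\fB_{d+1}^\circ),\qquad
h_0(a)=p'_!\big(e(T_{p'})\cdot j_!\,p^*a\big). \]

\begin{lemma}\label{lem:h0}
The map $h_0$ is injective.
\end{lemma}

\begin{proof}
The Poincar\'e dual of $h_0$ is, up to sign, the map
\[ H^*(\fB^\circ_{d+1})\lra H^*(\fB^\circ_d),\qquad
b\longmapsto p_*\big(e(T_p)\cdot j^*p'^*b\big). \]
We show that it is onto. Let $\mathcal A$ be the polynomial ring in variables
$z_{L,n}$, with $L$ as in Proposition \ref{prop:chains} and $n\ge1$. Sending $z_{L,n}$
to $\ch_n\RHom(L,E)$ defines a map $\theta_d:\mathcal A\to H^*(\fB_d^\circ)$. It is
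onto by Proposition \ref{prop:chains} and Lemma \ref{lem:depth}.

Put $c=c_1(Q)$. In the $K$-theory of $\fH^+$ we have $\RHom(L,E')=\RHom(L,E)-Q$. So
$p'^*\theta_{d+1}(z_{L,n})=p^*\theta_d(z_{L,n})-c^n/n!$. Moreover,
$p_*(e(T_p)\,c^n)=\pi_n$ for $n\ge0$, where $\pi_0=r$. Finally, the exact sequence
$0\to E(-\vc)\to E\to E_x\to0$ gives
\[ \pi_n=n!\;\theta_d(z_{\co,n}-z_{\co(\vc),n})\qquad(n\ge1). \]

Define a linear operator $\Phi$ on $\mathcal A$ as follows. First substitute
$z_{L,n}-c^n/n!$ for $z_{L,n}$ and expand in powers of $c$. Then replace $c^0$ by $r$,
and replace $c^n$ by $n!\,(z_{\co,n}-z_{\co(\vc),n})$ for $n\ge1$. By the formulas
above, the dual of $h_0$ sends $\theta_{d+1}(f)$ to $\pm\theta_d(\Phi f)$.

Let $\mathcal A_0\subseteq\mathcal A$ be the subring generated by the differences
$z_{L,n}-z_{\co,n}$. These differences are unchanged by the substitution, and
$\mathcal A$ is a polynomial ring over $\mathcal A_0$ in the $z_{\co,n}$. The operator
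$\Phi-r$ strictly lowers the degree in these variables. Hence $\Phi$ is bijective, and
the dual of $h_0$ is onto.
\end{proof}

\begin{theorem}\label{thm:Hecke}
For every $d\ge0$ there is an injective linear map $h:V_d\to V_{d+1}$ of degree zero.
\end{theorem}

\begin{proof}
Let $\fI(\fH)$ be the stack of inclusions in $\fH$ together with an automorphism of
the inclusion, taken modulo scalars. Define $\fI(\fH^+)$ in the same way. The
projection $\fI(\fH^+)\to\fI_d$ is proper, and $\fI(\fH^+)$ is open in $\fI(\fH)$.
Pullback followed by extension by zero gives a map
\begin{equation}\label{eq:first}
V_d\lra H^*_c(\fI(\fH)^\circ,\cl).
\end{equation}

An automorphism $g$ of $E'$ extends to $E$ exactly when it preserves the line
$Q\subset E'_x$. So $\fI(\fH)$ is a closed substack of the projective bundle
$\fH\times_{\fB_{d+1}}\fI_{d+1}$ over $\fI_{d+1}$. It is the zero locus of the section
\[ Q\lra E'_x\xrightarrow{\;g\;}E'_x\lra N \]
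of a twist of $T_{p'}$. The twist is by the line bundle that records the lift $g$ of
$\bar g$, and this line bundle is trivial where $\bar g=1$. The section has an Euler
class with support in $\fI(\fH)$. Multiplying by this class and integrating over the
fibres of the projective bundle gives a map of degree zero
\begin{equation}\label{eq:second}
H^*_c(\fI(\fH)^\circ,\cl)\lra V_{d+1}.
\end{equation}

Let $h$ be the composite of \eqref{eq:first} and \eqref{eq:second}. All operations
involved commute with restriction to the closed locus $\bar g=1$. On that locus the
section is zero, so its Euler class with support becomes $e(T_{p'})$. Therefore
$\rho h=h_0\rho$. The right-hand side is injective by
Proposition \ref{prop:identity} and Lemma \ref{lem:h0}. Hence $h$ is injective.
\end{proof}

\section{Positivity in genus zero and Kac polynomials of canonical algebras}

We now drop the assumptions on the ground field and state the two applications.

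\begin{theorem}\label{thm:HLV}
Let $k,r\ge1$, and let $\bmu=(\mu^1,\dots,\mu^k)$ be any tuple of partitions of $r$.
Then the genus zero polynomial $\HH_\bmu(q,t)$ has nonnegative integer coefficients.
\end{theorem}

\begin{proof}
Choose weights $p_i\ge2$ at least as large as the lengths of the $\mu^i$, and choose a
field as in Section 3. By Theorem \ref{thm:Mellit}, the coefficient of $t^d$ in
$\HH_\bmu$ is $A_{\bmu,d}-A_{\bmu,d-1}$, where $A_{\bmu,-1}=0$. Put $V_{-1}=0$. By
Theorem \ref{thm:pure}, the coefficient of $q^nt^d$ equals
\[ \dim V_d^{2n}-\dim V_{d-1}^{2n}. \]
This is nonnegative by Theorem \ref{thm:Hecke}.
\end{proof}

\begin{remark}\rm
Take $r=2$ and $\mu^i=(1,1)$ for all $i$. For $k=3$ the indecomposable bundles are
extension bundles as in \cite{CDR}, and $\HH_\bmu=1$. For $k=4$ we have
$\HH_\bmu=q+4+t$. In that case $A_{\bmu,0}=q+4$ is the Kac polynomial of the minimal
imaginary root of $\widetilde{\mathbb D}_4$, and $A_{\bmu,d}=q+5$ for all $d\ge1$.
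\end{remark}

Let $\Lambda=\End(T)$ be the canonical algebra of $\X$, and let $\mathbf v\ne0$ be a
dimension vector. By \cite{PS}, the absolutely indecomposable $\Lambda$-modules of
dimension vector $\mathbf v$ are counted by a polynomial $A_{\Lambda,\mathbf v}(q)$.

\begin{theorem}\label{thm:canonical}
For every weight type and every $\mathbf v$, the polynomial $A_{\Lambda,\mathbf v}$
has nonnegative integer coefficients.
\end{theorem}

\begin{proof}
The functor $\RHom(T,-)$ is a derived equivalence \cite{GL}, and it commutes with
field extensions. The indecomposable $\Lambda$-modules correspond to the
indecomposable sheaves $E$ with $\Ext^1(T,E)=0$ and to the shifts $E[1]$ of the
indecomposable negative bundles. Let $\alpha\in K_0(\X)$ correspond to $\mathbf v$.

If $\rk\alpha<0$, we are counting negative bundles of class $-\alpha$. So
$A_{\Lambda,\mathbf v}$ is zero or one of the $A_{\bmu,d}$, and
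Theorem \ref{thm:pure} applies.

If $\rk\alpha>0$, we are counting vector bundles $E$ with $\Ext^1(T,E)=0$. Each
summand $\co(\vx)$ of $T$ embeds into $\co(\vc)$, so this condition is equivalent to
$\Ext^1(\co(\vc),E)=0$. By Serre duality, it says that $E^\vee(\vc+\vw)$ is negative.
Thus $A_{\Lambda,\mathbf v}$ is again zero or one of the $A_{\bmu,d}$.

If $\rk\alpha=0$, we are counting torsion sheaves. Put $\delta=[\co(\vc)]-[\co]$. When
$\alpha$ is a positive multiple of $\delta$, each ordinary rational point contributes
one sheaf, and the $i$-th weighted point contributes $p_i$ sheaves. The total is
$q+1+\sum_i(p_i-1)$. Every other class contains at most one indecomposable torsion
sheaf, and the count is the constant $0$ or $1$.
\end{proof}

\end{document}
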